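\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\calC{\mathcal{C}}
\def\calE{\mathcal{E}}
\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\def\Kqc{K^{\mathrm{qc}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\begin{center}
{\LARGE Almost linear energy scaling and optimal regularity
of microstructures in the two-well problem with $\SO(2)$ invariance\\[5mm]}
{Claude. Autonomous unpublished manuscript}\\[5mm]
\begin{minipage}[c]{0.8\textwidth}\small
For two volume-preserving martensitic variants in two dimensions, Chan and
Conti proved that the minimum of elastic plus surface energy scales as
$\eps^{2/3}$ if the boundary datum is the average of two twins. We determine
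the exponent for every affine datum and every Lipschitz domain. In the relative
interior of the quasiconvex hull of the wells the exponent is $1$, and the
minimal energy lies between $\eps\exp(c\sqrt{|\ln\eps|})$ and
$\eps\exp(C\sqrt{|\ln\eps|\ln|\ln\eps|})$. The upper bound comes from exactly
stress-free deformations with gradient in $W^{s,p}$ for all $sp<1$, which is
the optimal range. The lower bound is ansatz-free and quantifies the rigidity
theorem of Dolzmann and M\"uller.
\end{minipage}
\end{center}

\section{Introduction}
A shape-memory alloy can follow an imposed deformation with almost no stress by
mixing its martensitic variants on a fine scale. In the theory of Ball and James
\cite{BJ87,BJ92}, the variants are the wells of a nonconvex energy density,
and the deformations which can be accommodated form the quasiconvex hull of the
wells. The amount of interface that this requires is measured by the singularly
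perturbed functional
\begin{equation}\label{eqE}
 E^\eps[u]=\int_\Omega\dist^2(Du,K)\,dx+\eps|D^2u|(\Omega)\,.
\end{equation}
We take a bounded Lipschitz domain $\Omega\subset\R^2$ and, for some $\alpha>0$,
\begin{equation}\label{eqK}
 K=\SO(2)\begin{pmatrix}1&-\alpha\\0&1\end{pmatrix}\cup
   \SO(2)\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}.
\end{equation}
Any two distinct wells with the same positive determinant can be brought to
this form by linear changes of variables \cite[Sect.~5]{BJ92}. The hull is
\cite{BJ92,Sverak}
\begin{equation}\label{eqhull}
 \Kqc=\{G:\ \det G=1,\ |Ge_1|\le1,\ |Ge_2|^2\le1+\alpha^2\}\,.
\end{equation}
On $K$ both inequalities are equalities. We denote by $U$ the relative
interior of $\Kqc$, where both are strict. For $F\in\R^{2\times2}$ we set
\begin{equation*}
 \calM_F=\{u\in W^{1,2}(\Omega;\R^2):\ Du\in BV,\ u(x)=Fx\text{ on }\partial\Omega\}
\end{equation*}
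and $\calE(\eps,F)=\inf_{\calM_F}E^\eps$.

Chan and Conti \cite{CC} found the scaling of $\calE(\eps,\mathrm{Id})$ on
rectangles; for small $\eps$ it is $\eps^{2/3}$. The identity lies on the
relative boundary of $\Kqc$, and their lower bound depends on this, since it
uses that horizontal fibers have no slack. The scaling for $F\in U$, which is the
generic case in the hull, remained open \cite{Lorent06,DPR}. Our main result
covers the whole hull. Throughout, $c$ and $C$ are positive constants which may
depend on $\alpha$, $F$ and $\Omega$, and $f\sim g$ means $cg\le f\le Cg$.

\begin{theorem}\label{thmenergy}
Let $K$ be as in (\ref{eqK}) and $F\in\Kqc\setminus K$. For all
sufficiently small $\eps>0$ the following holds.
\begin{enumerate}
\item[(i)] If $F\notin U$, then $c\eps^{2/3}\le\calE(\eps,F)\le C\eps^{2/3}$.
\item[(ii)] If $F\in U$, then
\begin{equation*}
 \eps\exp\Bigl(c\sqrt{|\ln\eps|}\Bigr)\le\calE(\eps,F)\le
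 \eps\exp\Bigl(C\sqrt{|\ln\eps|\,\ln|\ln\eps|}\Bigr)\,.
\end{equation*}
\end{enumerate}
\end{theorem}
\begin{proof}
Lemmas \ref{lemUBbdry} and \ref{lemLBbdry} give (i). Lemmas \ref{lemexact},
\ref{lemmollify} and \ref{lemLB} give (ii).
\end{proof}

As $F$ varies one therefore meets four regimes.
\begin{enumerate}
\item[W] On the wells, $F\in K$, the energy vanishes.
\item[BR] On the rest of the relative boundary of the hull, $F$ is the average
of a simple laminate, and branching gives the optimal scaling $\eps^{2/3}$.
This part of the theorem is a simple extension of \cite{CC}, anticipated in
\cite{DPR}. In contrast to \cite{CC}, we do not track the dependence on
$\alpha$ and on the domain.
\item[IN] In the interior the energy is $\eps^{1-o(1)}$. These data are not
averages of simple laminates, and Della Porta and R\"uland \cite{DPR} expected
their scaling to be no better than in regime BR. It is in fact much better.
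Still, $\calE/\eps$ grows faster than every power of $|\ln\eps|$; precisely,
$\ln(\calE/\eps)=|\ln\eps|^{1/2+o(1)}$.
\item[EX] Outside the hull the relaxed energy is positive, so that $\calE\sim1$.
\end{enumerate}

The low energy in regime IN is due to solutions of
\begin{equation}\label{eqincl}
 u\in W^{1,\infty}(\R^2;\R^2),\qquad Du\in K\text{ a.e. in }\Omega,\qquad
 u(x)=Fx\text{ outside }\Omega\,,
\end{equation}
whose gradient only barely fails to be in $BV$. We measure their regularity by
\begin{equation*}
 \omega_u(r)=\sup_{|h|\le r}\|Du(\cdot+h)-Du\|_{L^1(\R^2)}\,.
\end{equation*}
\begin{theorem}\label{thmreg}
Let $F\in U$. There is a solution $u$ of (\ref{eqincl}) such that, for small $r$,
\begin{equation*}
 \omega_u(r)\le r\exp\Bigl(C\sqrt{|\ln r|\,\ln|\ln r|}\Bigr)\,.
\end{equation*}
It obeys $Du\in W^{s,p}(\Omega)$ for all $s\in(0,1)$ and $p\ge1$ with $sp<1$.
Conversely, every solution of (\ref{eqincl}) satisfies
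$\omega_u(r)\ge r\exp(c\sqrt{|\ln r|})$ for small $r$.
\end{theorem}
\begin{proof}
The solution is constructed in Lemma \ref{lemexact}. For the converse, combine
Lemma \ref{lemmollify} with Lemma \ref{lemLB}.
\end{proof}

The range $sp<1$ cannot be enlarged, because a characteristic function in
$W^{s,p}$ with $sp\ge1$ is constant, and (\ref{eqincl}) has no solution using
only one well. In both theorems a factor $\sqrt{\ln|\ln\eps|}$, respectively
$\sqrt{\ln|\ln r|}$, separates the exponents in the upper and the lower bound.
We have not been able to decide whether it is needed. Wells with different
determinants are not treated here.

We close the introduction with a review of related work. The $\eps^{2/3}$ law
goes back to the scalar model of Kohn and M\"uller \cite{KM}; for geometrically
linear models on general domains see Conti and Misiats \cite{CM}. Solutions of
(\ref{eqincl}) were first obtained by convex integration, by M\"uller and
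\v Sver\'ak \cite{MS96,MS99}, see also \cite{DaMa}. Dolzmann and M\"uller
\cite{DM} proved that stress-free states with finite surface energy are locally
simple laminates. This leads to $\calE/\eps\to\infty$, without a rate. Lorent
\cite{Lorent06,Lorent09} reduced the search for algebraic lower bounds on
$\calE/\eps$ to a finite-element problem. Theorem \ref{thmenergy} shows that
for $F\in U$ no such bound holds. Logarithmic lower bounds caused by an
incompatible shape of the domain were obtained in \cite{GRTZ}.

Fractional regularity of convex integration solutions was first studied by
R\"uland, Zillinger and Zwicknagl, see \cite{RZZ}. For (\ref{eqincl}) the best
earlier result we know is that of \cite{DPR}, which gives $Du\in W^{s,p}$ for
$sp<\theta_0$, with some unspecified $\theta_0>0$. The link between regularity
and energy scaling, which we use in Lemma \ref{lemmollify}, is due to R\"uland,
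Taylor and Zillinger \cite{RTZ}. In models without frame indifference, with a
one-dimensional hull, laminates of higher order cost more than simple
ones \cite{RT23,HMR}, the opposite of what happens here. Expressions of the form
$\exp(-c\sqrt{|\ln\eps|})$ describe the energy of the Tartar square
\cite{RT22,Machill}, and our lower bound shares with those proofs the idea of
passing to finer scales alternately in the two coordinate directions.

Section \ref{secUB} contains the constructions, Section \ref{secLB} the lower
bounds.

\section{Upper bounds}\label{secUB}
The main work is the construction of the solution in Theorem \ref{thmreg},
so we begin with it. The energy estimates follow in Section \ref{secUBenergy}.
In this section points of $\R^2$ are written $z=(x,y)$.

\subsection{Proof of the upper bound in Theorem \ref{thmreg}}
We iterate a replacement which depends on a small parameter $\eta$ and has two
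steps. The first one moves the gradient to distance $\eta$ from the set
$\{|Ge_1|=1\}$, using a number of pieces which does not depend on $\eta$. The
second one fills each piece with exact twins, except for layers of relative
thickness $\eta$ in which the twins end. In these layers the gradient is back in
a fixed compact subset of $U$. The point is that the total length of the
unfinished cells grows much more slowly than their size decreases.

We measure this by
\begin{equation*}
 I_\gamma(O)=\int_O\dist(z,\partial O)^{\gamma-1}dz\,,\qquad\gamma\in(0,1/2]\,,
\end{equation*}
for bounded open sets $O$. This quantity is additive on disjoint open sets,
homogeneous of degree $1+\gamma$ under dilations, and changes by a bounded factor
under bi-Lipschitz maps of the plane. Since $\Omega$ is Lipschitz,
$I_\gamma(\Omega)\le C/\gamma$. No construction and no constant below depends
on $\gamma$ or $\eta$, unless this is displayed. We call a parallelogram
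a \emph{tile} if its diameter is at most $C$ and its area at least $c$.

\begin{lemma}\label{lemcount}
Let $O\subset\R^2$ be bounded and open.
\begin{enumerate}
\item[(i)] If $\partial O$ is contained in a compact connected set $Z$ of length
at most $L$, and $\dist(\cdot,\partial O)\le\rho\le L$ in $O$, then
$I_\gamma(O)\le C\gamma^{-1}L\rho^\gamma$.
\item[(ii)] If $T$ is a tile, then $O$ is, up to a null set, a disjoint union of
sets $z_i+r_iT$ with $\sum_ir_i^{1+\gamma}\le CI_\gamma(O)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $r\le L$ the $r$-neighborhood of $Z$ has area at most $CLr$. Summing over
$r=2^{-j}\rho$ gives (i). For (ii), an affine map reduces to the case of a square.
In the Whitney decomposition of $O$ one has $\dist(\cdot,\partial O)\sim r_i$
on the $i$-th square.
\end{proof}

The constraint $\det Du=1$ is handled by generating functions, the classical
device for area-preserving maps. We write symmetric matrices as
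$N=(a,b,d)=(N_{11},N_{12},N_{22})$ and define, for $b>0$,
\begin{equation*}
 \Gamma(N)=\begin{pmatrix}1/b&-d/b\\a/b&b-ad/b\end{pmatrix}.
\end{equation*}
Then $\det\Gamma(N)=1$, $|\Gamma(N)e_1|^2=(1+a^2)/b^2$, and
\begin{equation*}
 Q(N):=|\Gamma(N)e_2|^2=d^2(1+a^2)/b^2-2ad+b^2\,.
\end{equation*}
If $b=\sqrt{1+a^2}$, then $Q=1+(a-d)^2$. Hence
\begin{align}
 \Gamma(N)\in U&\iff b>\sqrt{1+a^2}\ \text{ and }\ Q(N)<1+\alpha^2,\label{eqU}\\
 \Gamma(N)\in K&\iff b=\sqrt{1+a^2}\ \text{ and }\ a-d=\pm\alpha\,.\label{eqwell}
\end{align}
Let $S\in C^{1,1}(\R^2)$ coincide with $\frac12z\cdot N_0z$ outside a
parallelogram $T$, and assume $S_{xy}\ge1$ almost everywhere. Then $X=(S_y,y)$ is
a bi-Lipschitz map of the plane, linear outside $T$, and
\begin{equation}\label{eqgen}
 u=(x,S_x)\circ X^{-1}\qquad\text{satisfies}\qquad Du\circ X=\Gamma(D^2S)\,.
\end{equation}
Outside the parallelogram $X(T)$ one has $u(z)=\Gamma(N_0)z$. It therefore
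suffices to construct scalar functions $S$. We shall also use that $K$ and $U$
are invariant under $G\mapsto RG$, $R\in\SO(2)$, and under the reflection
$G\mapsto JGJ$, $J=\mathrm{diag}(-1,1)$. The latter corresponds to
$(a,b,d)\mapsto(-a,b,-d)$.

Piecewise quadratic functions will be obtained by integration. Let
$\varphi(\xi,y)$ be continuous and piecewise affine, with finitely many pieces
and no horizontal edge. Assume that for each $y$ the function $\varphi(\cdot,y)$
has compact support and integral zero. Then
$W(\xi,y)=\int_{-\infty}^\xi\varphi(\xi',y)\,d\xi'$ is of class $C^{1,1}$. It is
quadratic on each polygon obtained by cutting the pieces along the horizontal
lines through the vertices. Since an edge moves with velocity
$d\xi/dy=-[\varphi_y]/[\varphi_\xi]$, where brackets denote jumps,
\begin{equation}\label{eqWyy}
 W_{\xi\xi}=\varphi_\xi,\qquad W_{\xi y}=\varphi_y,\qquad
 |W_{yy}|\le\sum\frac{[\varphi_y]^2}{|[\varphi_\xi]|}\,.
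\end{equation}
The sum runs over the edges which meet the horizontal line considered.

Our basic cell is related to the rhombic constructions of Conti and Theil
\cite{CT}. What we need in addition is that $(W_{\xi\xi},W_{\xi y})$ takes only
three values, which can be prescribed exactly. For $v_1,v_2>0$ let
\begin{equation*}
 T(v_1,v_2)=\bigl\{-\min\{v_1(1-y),v_2(1+y)\}<\xi<\min\{v_1(1+y),v_2(1-y)\}\bigr\}.
\end{equation*}
This is a parallelogram with two vertices at $(0,\pm1)$.

\begin{lemma}\label{lemcell}
Let $\kappa,v_1,v_2>0$ and $0<k_1<k_2$ satisfy
\begin{equation}\label{eqbalance}
 \frac{k_1v_1^2}{k_1+\kappa}=\frac{k_2v_2^2}{k_2+\kappa}\,.
\end{equation}
Set $m_i=k_iv_i/(k_i+\kappa)$, $T=T(v_1,v_2)$, $T_c=T(m_1,m_2)$ and
$y_0=\frac{v_1-v_2}{v_1+v_2}>0$. There is $W\in C^{1,1}(\R^2)$, vanishing
outside $T$, such that
\begin{gather*}
 (W_{\xi\xi},W_{\xi y})=(-\kappa,0)\ \text{ in }T_c,\qquad
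 (W_{\xi\xi},W_{\xi y})\in\{(k_1,-k_1v_1),(k_2,k_2v_2)\}\ \text{ in }T\setminus T_c,\\
 |W_{yy}|\le C\Bigl(k_1v_1^2+k_2v_2^2+\frac{(k_1v_1+k_2v_2)^2}{k_2-k_1}\Bigr).
\end{gather*}
It is quadratic on each of the (possibly degenerate) trapezoids into which $T$
is cut by $\partial T_c$, the lines $y=\pm y_0$, and the two segments which join
the lateral vertices of $T_c$ to the corresponding ones of $T$.
\end{lemma}
\begin{proof}
In $T\cap\{\xi\ge0\}$ we set
\begin{equation*}
 \varphi=\max\bigl\{-\kappa\xi,\ k_1(\xi-v_1(1+y)),\ k_2(\xi-v_2(1-y))\bigr\}.
\end{equation*}
We extend it by $\varphi(-\xi,-y)=-\varphi(\xi,y)$, and by zero outside $T$. The
result is continuous and equals $-\kappa\xi$ in $T_c$. The right vertex of $T$
has height $-y_0$. By (\ref{eqbalance}), $m_1v_1=m_2v_2$, so the right
vertex of $T_c$ has height $y_0$. The last two affine functions meet along the
segment between these vertices, and no edge is horizontal.

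Let $A(y)=\int_0^\infty\varphi(\xi,y)\,d\xi$. For $y_0\le|y|\le1$ we have
$A(y)=-\frac12\kappa m_1v_1(1-|y|)^2$, which is even. On $[-y_0,y_0]$ the function
$A$ is a quadratic polynomial. Its odd part is linear and vanishes at $y_0$, hence
it is zero. Thus $\int_\R\varphi\,d\xi=A(y)-A(-y)=0$, and (\ref{eqWyy}) gives the
assertion.
\end{proof}

The same device ends a band of three layers, with a small change of the Hessian.
\begin{lemma}\label{lemcap}
Let $g\in C^1(\R)$ be even and supported in $[-w,w]$, with $g''=-\kappa<0$ for
$|\xi|<w'$ and $g''=k>0$ for $w'<|\xi|<w$. Let $\vartheta\in(0,1)$. There is
$W\in C^{1,1}(\R^2)$, quadratic on each of a bounded number of polygons, such that
$W=g(\xi)$ for $y\le0$, $W=0$ for $|\xi|\ge w$ or $y\ge w/\vartheta$, and
\begin{equation*}
 \dist\bigl(D^2W,\{-\kappa,0,k\}\,e_1\otimes e_1\bigr)\le C(1+k)^2\vartheta\,.
\end{equation*}
\end{lemma}
\begin{proof}
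Let $\varphi$ be odd in $\xi$ and, for $\xi\ge0$,
\begin{equation*}
 \varphi=\min\bigl\{0,\ \max\{-\kappa\xi,\ k(\xi-w),\ (k+\vartheta)(\xi-w+\vartheta y)\}\bigr\}.
\end{equation*}
Then $\varphi=g'$ for $y\le0$, and $\varphi=0$ for $y\ge w/\vartheta$. On each edge
either $[\varphi_y]=0$, or $|[\varphi_y]|=(k+\vartheta)\vartheta$ and
$|[\varphi_\xi]|\ge\vartheta$. We conclude by (\ref{eqWyy}).
\end{proof}

We next choose the states which will appear where the twins end. For a symmetric
matrix $H$, $t,\nu>0$ and $\lambda<4t$ we set $n=(\nu,1)$, $\tilde n=(-\nu,1)$ and
\begin{equation}\label{eqN}
 N(H,t,\nu,\lambda)=H+t\,n\otimes n+\frac{t\lambda}{4t-\lambda}\,\tilde n\otimes\tilde n
 =H+\lambda\,e_2\otimes e_2+\frac{\hat n\otimes\hat n}{4t-\lambda}\,,
\end{equation}
where $\hat n=(2t\nu,2t-\lambda)$. The second equality is checked entry by entry.

\begin{lemma}\label{lemstates}
For $\sigma\in[0,\alpha]$ let $H_\sigma=(0,1,-\sigma)$ and
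$t_\sigma=(\sigma+\alpha)/(2-\nu\alpha)$. If $\nu>0$ is small enough, then $\Gamma$
maps the compact set
\begin{equation*}
 \calN=\bigl\{N(H_\sigma,t_\sigma,\nu,\lambda):\ \sigma\in[0,\alpha],\
 \lambda\in\{\sigma-\alpha,\,0,\,\sigma+\alpha\}\bigr\}
\end{equation*}
into $U$.
\end{lemma}
\begin{proof}
We verify (\ref{eqU}); all estimates are uniform in $\sigma$. Write $t=t_\sigma$.
If $\lambda\in\{\sigma-\alpha,0\}$, then $\lambda\le0$, so that $a=O(\nu^2)$ and
$t\nu\le b-1\le2t\nu$. This gives the first condition. As $\nu\to0$, the entry
$d=-\sigma+4t^2/(4t-\lambda)$ tends to $\alpha(\alpha-\sigma)/(\sigma+3\alpha)$ or to
$(\alpha-\sigma)/2$. Both values lie in $[0,\alpha/2]$, and $Q=1+d^2+O(\nu)$.

If $\lambda=\sigma+\alpha$, then $2t-\lambda=t\nu\alpha$, and the matrix is
$(0,1,\alpha)+\mu(4,2\alpha,\alpha^2)$ with $\mu=t^2\nu^2/(4t-\lambda)\sim\nu^2$. The
first condition is clear for small $\mu$. At $(0,1,\alpha)$ we have $Q=1+\alpha^2$
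and $\nabla Q=(-2\alpha,2-2\alpha^2,2\alpha)$. Therefore
$Q=1+\alpha^2-(4\alpha+2\alpha^3)\mu+O(\mu^2)$.
\end{proof}

We fix such a $\nu$, and a compact neighborhood $\calN'$ of $\calN$ with
$\Gamma(\calN')\subset U$. Let $\calC$ be the smallest set which contains $F$ and
$\Gamma(\calN')$ and is invariant under rotations and under $G\mapsto JGJ$. It is a
compact subset of $U$, and it does not change during the iteration.

\begin{lemma}[First step]\label{lemA}
For every $G\in\calC$ and $\eta\in(0,1/2)$ there are a tile $T$ and a Lipschitz map
$u$ with $u(z)=Gz$ outside $T$, which in $T$ is affine on each of a bounded number
of convex polygons. Its gradients $G'$ on these polygons satisfy
\begin{equation}\label{eqnear}
 \det G'=1,\qquad\frac1{|G'e_1|}-1\sim\eta,\qquad|G'e_2|^2\le1+\alpha^2-c\,.
\end{equation}
\end{lemma}
\begin{proof}
After a rotation, $Ge_2=b_0e_2$, so that $G=\Gamma(N_0)$ with $N_0=(a_0,b_0,0)$.
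Uniformly on $\calC$ we have $b_0\ge\sqrt{1+a_0^2}+c$ and $b_0^2\le1+\alpha^2-c$.
The convex function
\begin{equation*}
 f(k)=\sqrt{1+(a_0+k)^2}-b_0
\end{equation*}
has two simple zeros $-\kappa<0<k_*$, with $\kappa\sim k_*\sim f'(k_*)\sim1$. For small
$\vartheta>0$ we can thus find $k_1<k_*<k_2$ at which $f(k)/\sqrt{k(k+\kappa)}$ equals
$-\vartheta$ and $\vartheta$, respectively. Let $v_i=|f(k_i)|/k_i$. Then
(\ref{eqbalance}) holds and $v_1\sim v_2\sim k_2-k_1\sim\vartheta$.

Let $W$ be given by Lemma \ref{lemcell}, with $\xi=x$. In each piece
$W_{xy}=f(W_{xx})$, which says that $N_0+D^2W$ satisfies $b=\sqrt{1+a^2}$. Moreover
$|W_{xy}|+|W_{yy}|\le C\vartheta$. We take $S=\frac12z\cdot N_0z+(1-\eta)W$.
The function $b-\sqrt{1+a^2}$ is concave and Lipschitz, hence its value at $D^2S$ is
comparable to $\eta$. Further, $Q(D^2S)=b_0^2+O(\vartheta)$. We fix $\vartheta$ small,
independently of $G$ and $\eta$, and define $u$ by (\ref{eqgen}).
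\end{proof}

In the second step the twins cross a zigzag interface and turn into an inclined
laminate between two states of $U$, as in a crossing-twin pattern \cite{Bhatta}.
That laminate is then ended with Lemma \ref{lemcap}.

\begin{lemma}[Second step]\label{lemB}
There is $\eta_0\in(0,1/2)$ with the following property. If $\eta\le\eta_0$ and $G'$
satisfies (\ref{eqnear}), then there are a tile $T$, a Lipschitz map $u$ with
$u(z)=G'z$ outside $T$, and disjoint open sets $O,R\subset T$ which cover $T$ up
to a null set, such that $Du$ is locally constant on $O\cup R$ and
\begin{equation*}
 Du\in K\text{ in }O,\quad Du\in\calC\text{ in }R,\quad
 I_\gamma(O)\le C\gamma^{-2}\eta^{-1},\quad I_\gamma(R)\le C\gamma^{-1}\eta^\gamma.
\end{equation*}
\end{lemma}
\begin{proof}
After a rotation and possibly a reflection, $G'=\Gamma(N_0)$ with
$N_0=(0,b_0,-\sigma)$, $b_0-1\sim\eta$ and $\sigma\ge0$. For small $\eta_0$,
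(\ref{eqnear}) gives $\sigma\le\alpha-c$. We shall construct a generating function
with Hessian in $\calN'$ or as in (\ref{eqwell}). The map $X$ is then uniformly
bi-Lipschitz, so it suffices to estimate $I_\gamma$ before applying $X$. We use a
small parameter $\vartheta$; constants in $O(\cdot)$ do not depend on it.

{\bf Step 1: A core and two thin layers.}
Let $\kappa\sim\eta$ be the positive solution of $b_0-\kappa/\nu=\sqrt{1+\kappa^2}$. We
apply Lemma \ref{lemcell} in the coordinates $(\xi,y)$, $\xi=x+y/\nu$, with
\begin{equation*}
 k_1=\nu^2t_\sigma,\qquad k_2=k_1+\vartheta,\qquad v_1=\vartheta\,,
\end{equation*}
and $v_2$ determined by (\ref{eqbalance}). Then $v_2=\vartheta(1+O(\eta))$,
$y_0\le1/2$, and $W_{\xi y}$, $W_{yy}$ are $O(\vartheta)$. Let
$S=\frac12z\cdot N_0z+W$. Since $\nabla\xi=n/\nu$, in each of the three trapezoids of
the core $T_c$ the Hessian of $S$ is a matrix $H$ with
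\begin{equation*}
 H_{11}=-\kappa,\qquad H_{12}=\sqrt{1+\kappa^2},\qquad H=H_\sigma+O(\vartheta+\eta)\,.
\end{equation*}
In the layers $T\setminus T_c$ it is $H_\sigma+t_\sigma n\otimes n+O(\vartheta+\eta)$.
As $S$ is $C^1$, the jump of $D^2S$ across a lateral edge of a core trapezoid has
the form $t'n'\otimes n'$, where $n'=(\nu',1)$ is normal to the edge and
$(t',\nu')=(t_\sigma,\nu)+O(\vartheta+\eta)$. We set
\begin{equation*}
 \lambda_\pm=H_{11}-H_{22}\mp\alpha=\sigma\mp\alpha+O(\vartheta+\eta)\,.
\end{equation*}
By (\ref{eqwell}), $\Gamma(H+\lambda_\pm e_2\otimes e_2)\in K$. For small $\vartheta$
and $\eta_0$ we have $\lambda_+<0<\lambda_-<4t'$.

{\bf Step 2: One band of twins.}
Fix a core trapezoid and an interval $I$ of heights in it, of length $2h$. We move
the center of $I$ to $y=0$. Let $g\in C^1(\R)$ be even and supported in $[-h,h]$,
with $g''=\lambda_+$ on a central interval and $g''=\lambda_-$ on the rest of
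$(-h,h)$. In the core we add $g(y)$ to $S$. Near each of the two lateral edges we
proceed as follows.

Take the point of the edge at height $0$ as origin, and let $\tilde y=y-\nu'x$, so
that $n'\cdot z=2y-\tilde y$. Let $S_H$ be the quadratic polynomial which equals $S$
in the core trapezoid. Replacing $z$ by $-z$ if necessary, near the origin
$S=S_H+\frac{t'}2(2y-\tilde y)_+^2$. The function
\begin{equation*}
 \zeta(y)=2y-\frac{g'(y)}{2t'}
\end{equation*}
is odd, strictly increasing because $g''<4t'$, and equal to $2y$ for $|y|\ge h$.
We define an even function $\tilde g$, supported in $[-2h,2h]$, by
$\tilde g'(\zeta(y))=g'(y)/2$. Where $g''(y)=\lambda$ one has
$\tilde g''(\zeta(y))=t'\lambda/(4t'-\lambda)$. Let $\tilde W$ be the function
obtained from $\tilde g$ by Lemma \ref{lemcap}. We replace $S$ by
\begin{equation}\label{eqzigzag}
 \begin{cases}
 S_H+g(y)&\text{if }\tilde y\ge\zeta(y),\\
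 S_H+\frac{t'}2(2y-\tilde y)^2+\tilde W(\tilde y,y-h)&\text{if }\tilde y<\zeta(y).
 \end{cases}
\end{equation}
On the curve $\tilde y=\zeta(y)$ the function $\tilde W(\tilde y,y-h)$ agrees to first
order with $\tilde g(\tilde y)$, and $t'(2y-\tilde y)=g'(y)/2=\tilde g'(\tilde y)$.
The gradient of the second expression minus $S_H$ is therefore
\begin{equation*}
 \tfrac12g'(y)(2e_2-\nabla\tilde y)+\tfrac12g'(y)\nabla\tilde y=g'(y)e_2\,,
\end{equation*}
as for the first one. The two expressions coincide on the part of the curve with
$y\le-h$, hence on all of it, and (\ref{eqzigzag}) is $C^1$.

In the first region, for $|y|<h$, the Hessian is $H+\lambda_\pm e_2\otimes e_2$. In
the second one it is $N(H,t',\nu',\lambda)+O(\vartheta)$ with
$\lambda\in\{\lambda_+,0,\lambda_-\}$, by (\ref{eqN}). We now fix $\vartheta$, and then
$\eta_0$, so small that these last matrices and all Hessians in the layers belong to
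$\calN'$. From here on constants may depend on $\vartheta$.

Apart from the addition of $g(y)$ in the core, the modification takes place in a
ball of radius $Ch$ about the origin. On the core side of the edge it is supported in
$\{|y|\le h\}$, and on the other side in $\{|\tilde y|\le2h\}$. Since $\tilde y=2y$ on
the edge, disjoint intervals $I$ give modifications with essentially disjoint
supports.

{\bf Step 3: Choice of the bands.}
Let $\rho(y)=\dist(y,\{\pm1,\pm y_0\})$. At height $y$ the core has width at least
$c\rho(y)$. The width of a layer trapezoid adjacent to a lateral edge of the core is
an affine function of $y$. It vanishes at one end and is comparable to
$v_i-m_i\sim\eta$ at the other, so it is at least $c\eta\rho(y)$. All lateral edges of
the trapezoids have $|d\xi/dy|\le C$. Hence a ball of radius $c\eta\rho(y)$, centered
at height $y$ on a lateral edge of the core, meets only the two trapezoids which
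share that edge.

We partition $(-1,1)\setminus\{\pm y_0\}$ into intervals $I$ with
$|I|\sim\eta\rho$ on $I$, with constants so small that the balls of Step 2 are
contained in the balls just described, and those at opposite edges are disjoint.
We perform Step 2 for every $I$. The modifications are $C^{1,1}$ with uniformly bounded
Hessian and have essentially disjoint supports in $\overline T$. The resulting
function is therefore $C^{1,1}$.

Each $I$ produces three trapezoids on which (\ref{eqwell}) holds. Let $O$ be the
union of their interiors. They have perimeter at most $C$ and height at most $|I|$,
and each dyadic range of $\rho$ contains at most $C/\eta$ intervals. Lemma
\ref{lemcount}(i) gives
\begin{equation*}
 I_\gamma(O)\le C\gamma^{-1}\sum_I|I|^\gamma\le C\gamma^{-2}\eta^{-1}.
\end{equation*}
Let $Z$ be the union of the boundaries of the layer trapezoids, of the zigzags,
and of the edges of the pieces of $\tilde W$ in the second region of
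(\ref{eqzigzag}). This set is compact and connected, and has length at most
$C+C\sum_I|I|\le C$. The open set $R=T\setminus(Z\cup\overline O)$ has its boundary in
$Z$ and lies within distance $C\eta$ of $\partial T$. On it the Hessian is locally
constant and in $\calN'$. Lemma \ref{lemcount}(i) gives
$I_\gamma(R)\le C\gamma^{-1}\eta^\gamma$.
\end{proof}

It remains to iterate the two steps.
\begin{lemma}\label{lemexact}
Let $F\in U$. There is a solution $u$ of (\ref{eqincl}) such that
\begin{equation}\label{eqomega}
 \omega_u(r)\le r^{1-\gamma}\exp\Bigl(\frac C\gamma\ln\frac1\gamma\Bigr)
 \qquad\text{for all }r\in(0,1),\ \gamma\in(0,1/2]\,.
\end{equation}
It has the regularity stated in Theorem \ref{thmreg}.
\end{lemma}
\begin{proof}
Set $u_0(z)=Fz$, $R_0=\Omega$ and $\eta_n=\eta_0n^{-n}$ for $n\ge1$. Assume that
$Du_{n-1}$ is locally constant and in $\calC$ on the open set $R_{n-1}$. By Lemma
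\ref{lemcount}(ii) we cover each component of $R_{n-1}$ with copies of the tile of
Lemma \ref{lemA}, for $\eta=\eta_n$, and insert rescaled copies of the corresponding
map. By Lemma \ref{lemcount}(i), the resulting polygons have total $I_\gamma$ at most
$C\gamma^{-1}I_\gamma(R_{n-1})$. We cover each polygon in the same way with the tiles
of Lemma \ref{lemB}. We obtain a Lipschitz map $u_n$, equal to $u_{n-1}$ outside
$R_{n-1}$, and disjoint open sets $O_n,R_n$ which cover $R_{n-1}$ up to a null set.
On them $Du_n$ is locally constant, with values in $K$ and $\calC$ respectively, and
\begin{equation*}
 I_\gamma(O_n)\le C\gamma^{-3}\eta_n^{-1}I_\gamma(R_{n-1}),\qquad
 I_\gamma(R_n)\le C\gamma^{-2}\eta_n^\gamma I_\gamma(R_{n-1})\,.
\end{equation*}
In particular $|R_n|\le CI_{1/2}(R_n)\to0$. The $u_n$ are uniformly Lipschitz and
converge to a solution $u$ of (\ref{eqincl}), with $u=u_n$ on $O_n$.

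From $I_\gamma(R_0)\le C/\gamma$ and the recursion,
\begin{equation*}
 \ln I_\gamma(O_n)\le Cn\ln\frac n\gamma-\gamma\sum_{j<n}j\ln j\,.
\end{equation*}
For $n\ge3$ the last sum is at least $cn^2\ln n$. If $C_1$ is large, the right-hand
side is thus at most $-n$ for $n\ge C_1/\gamma$. For the other $n$ it is at most
$C\gamma^{-1}\ln(1/\gamma)$. Hence
$\sum_nI_\gamma(O_n)\le\exp(C\gamma^{-1}\ln(1/\gamma))$.

If $z\in O_n$ and $\dist(z,\partial O_n)>r\ge|h|$, then $Du(z+h)=Du(z)$. The
other points of $O_n$ have measure at most $r^{1-\gamma}I_\gamma(O_n)$, and the
complement of $\Omega$ contributes at most $Cr$ to $\omega_u(r)$. This proves
(\ref{eqomega}). The choice $\gamma=(\ln|\ln r|/|\ln r|)^{1/2}$ gives the bound in
Theorem \ref{thmreg}. Finally, $Du$ is bounded, so
$\|Du(\cdot+h)-Du\|_{L^p}^p\le C_{\gamma,p}|h|^{1-\gamma}$. This implies
$Du\in W^{s,p}$ whenever $sp<1-\gamma$.
\end{proof}

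\subsection{Proof of the upper bound in Theorem \ref{thmenergy}}\label{secUBenergy}
For $F\in U$ we mollify the exact solution, following \cite{RTZ}.
\begin{lemma}\label{lemmollify}
If $u$ solves (\ref{eqincl}) and $\eps\in(0,1)$, then
$\calE(\eps,F)\le C(\omega_u(\eps)+\eps)$.
\end{lemma}
\begin{proof}
Let $v=u-Fz$ and $w=\chi v$, where
$\chi=\min\{1,(\dist(\cdot,\R^2\setminus\Omega)/\eps-1)_+\}$. Since
$|v|\le C\dist(\cdot,\partial\Omega)$, we have $|Dw|\le C$ and
$\|Dw-Dv\|_{L^1}\le C\eps$. Let $\varrho_\eps$ be a mollifier supported in the ball
of radius $\eps$. Then $u_\eps=Fz+\varrho_\eps*w\in\calM_F$. Both
$\|Du_\eps-Du\|_{L^1}$ and $\eps\|D^2u_\eps\|_{L^1}$ are bounded by
$C(\omega_u(\eps)+\eps)$, and $\dist^2(Du_\eps,K)\le C|Du_\eps-Du|$ in $\Omega$.
\end{proof}

On the boundary of the hull we use the branching of \cite{KM,CC}.
\begin{lemma}\label{lemUBbdry}
If $F\in\Kqc\setminus(U\cup K)$ and $\eps\in(0,1)$, then $\calE(\eps,F)\le C\eps^{2/3}$.
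\end{lemma}
\begin{proof}
Assume $|Fe_1|=1$; the other case is the same with the coordinates exchanged. There
are $\lambda_1<0<\lambda_2$ with $F+\lambda_iFe_1\otimes e_2\in K$. We take
$u=Fz+vFe_1$ with $v$ scalar, so that
$\dist(Du,K)\le|v_x|+\dist(v_y,\{\lambda_1,\lambda_2\})$. Define $\theta\in(0,1)$ by
$\theta\lambda_1+(1-\theta)\lambda_2=0$.

In a rectangle $(0,\ell)\times(0,h)$ with $h\le\ell$, let $v(x,0)=0$ and let
$v_y=\lambda_1$ for $y\in(0,\theta h/2)\cup(b(x),b(x)+\theta h/2)$, $v_y=\lambda_2$
otherwise. Here $b$ is affine, $b(0)=\theta h/2$ and $b(\ell)=h/2$. This joins a
sawtooth of period $h$ to one of period $h/2$, with energy at most
$C(h^3/\ell+\eps\ell)$.

In a square of side $r\ge\eps$ we go from the vertical midline to the sides with
$\ell_i=3^{-i-1}r$ and $h_i=2^{-i}r/n$, where $n=\lceil(r/\eps)^{1/3}\rceil$. At the
first $i$ with $\ell_i\le h_i$ we interpolate linearly to zero. The energy, including
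the jump of $Du$ on the boundary of the square, is at most
\begin{equation*}
 C\sum_{i\ge0}\Bigl(\frac{r^2}{n^2}\Bigl(\frac34\Bigr)^i+\eps nr\Bigl(\frac23\Bigr)^i\Bigr)
 \le C\eps^{2/3}r^{4/3}.
\end{equation*}
We do this in all Whitney squares of $\Omega$ of side at least $\eps$, and set $v=0$
on the remaining set, which has area at most $C\eps$. There are at most $C2^j$ squares
of side $2^{-j}$, and the sum over $j$ converges.
\end{proof}

\section{Lower bounds}\label{secLB}
\subsection{General strategy}
In this section $x=(x_1,x_2)$. We rescale $x_2$ by the factor $\sqrt{1+\alpha^2}$,
which changes the energy by a bounded factor, and identify a matrix with the pair
$(p,q)\in\mathbb C^2$ of its columns. We write $p\cdot q$ for the real scalar product
and $p\wedge q=(ip)\cdot q$. With $\omega_0\in(0,\pi/2)$ given by
$\sin\omega_0=(1+\alpha^2)^{-1/2}$,
\begin{align*}
 K&=\{(p,q):\ |p|=1,\ q=e^{i\omega}p,\ \omega\in\{\omega_0,\pi-\omega_0\}\},\\
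 U&=\{(p,q):\ |p|<1,\ |q|<1,\ p\wedge q=\sin\omega_0\}.
\end{align*}
Let $F=(p_*,q_*)$. We fix $u\in\calM_F$ with $E^\eps[u]\le1$ and a measurable choice
$(P,Q)$ of a point of $K$ closest to $Du$, and we set
\begin{equation*}
 v=u-Fx,\qquad\delta=\int_\Omega\dist(Du,K)\,dx,\qquad N=2+|D^2u|(\Omega)\,.
\end{equation*}

If $F\notin U$, one component of $v$ is controlled by the elastic energy, and an
interpolation suffices. If $F\in U$ there is no such control. We consider instead the
mixed derivative $\partial_1\partial_2u$, which vanishes on exact laminates. The
boundary data force it to be nonzero at the scale $1/N$. It can be computed either as
$\partial_2p$ or as $\partial_1q$, and the geometry of $K$ does not allow both
expressions to be free of cancellations. Its mass therefore grows by a fixed factor
whenever the scale is reduced by a power of $N$. The mass never exceeds $CN$, so this
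can happen only $C\ln N$ times before the scale $\delta$ is reached.

The geometric input is the following.
\begin{lemma}\label{lemgeom}
There is $\tau\in(0,1)$ such that, with $\beta=\tau/8$ and $\psi(s)=s-\beta s^2$, the
following holds. Let $p^+\ne p^-$ be unit vectors, $s=|p^+-p^-|$ and $a=(p^+-p^-)/s$.
If $(p,q),(p',q')\in K$, and both $p$ and $p'$ are within distance $2\tau$ of the set
$\{p^+,p^-\}$, then
\begin{equation}\label{eqgeom}
 (1-\beta s)\,a\cdot(q'-q)\le(1-\beta\tau)\,\psi(|q'-q|)\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $s'=|q'-q|$. We claim that, for $\tau$ small enough,
\begin{equation}\label{eqalt}
 a\cdot(q'-q)\le(1-\tau)s'\qquad\text{or}\qquad s'\le s-\tau\,.
\end{equation}
Otherwise there are counterexamples with $\tau\to0$. After a rotation,
$\{p^+,p^-\}=\{e^{\pm i\phi}\}$ with $\phi\in(0,\pi/2]$, and $a=\pm i$. Write
$q=e^{i\theta}$, $q'=e^{i\theta'}$, and pass to a convergent subsequence. The vector
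$q'-q$ is nonzero and parallel to $ie^{i(\theta+\theta')/2}$. In the limit, therefore,
\begin{equation*}
 \theta+\theta'\in2\pi\Z,\qquad s'\ge2\sin\phi,\qquad
 \theta=\omega+\sigma\phi,\qquad\theta'=\omega'+\sigma'\phi\,,
\end{equation*}
with $\omega,\omega'\in\{\omega_0,\pi-\omega_0\}$, $\sigma,\sigma'\in\{\pm1\}$ and
$\phi\in[0,\pi/2]$. Since $0<\omega+\omega'<2\pi$, necessarily $\sigma=\sigma'$ and
$\phi>0$. Then $s'>0$ forces $\omega\ne\omega'$. Thus $\omega+\omega'=\pi$,
$\phi=\pi/2$, and $s'=2\cos\omega_0<2\sin\phi$, a contradiction.

In the first case of (\ref{eqalt}) we use $\psi(s')\ge(1-2\beta)s'$ and
$1-\tau\le(1-\beta\tau)(1-2\beta)$. In the second one,
$1-\beta s\le(1-\beta\tau)(1-\beta s')$. Both give (\ref{eqgeom}).
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{thmenergy}(i)}
We use the averaging argument of \cite{CC}.
\begin{lemma}\label{lemLBbdry}
If $F\in\Kqc\setminus(U\cup K)$ and $\eps$ is small, then $\calE(\eps,F)\ge c\eps^{2/3}$.
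\end{lemma}
\begin{proof}
By symmetry we may assume $|p_*|=1$. Let $w=p_*\cdot v$ and $E=E^\eps[u]$. Then
$\partial_1w\le\dist(Du,K)$ and $\partial_1w$ has average zero. Hence
$\|w\|_{L^1}\le C\|\partial_1w\|_{L^1}\le CE^{1/2}$.

If $(p,q)\in K$ satisfied $p_*\cdot(p-p_*)=p_*\cdot(q-q_*)=0$, then $p=p_*$, and
$q=q_*$ because the determinants agree. This is excluded, so by compactness
$|Dw|\ge c-C\dist(Du,K)$. On a fixed square in $\Omega$ we apply the interpolation
inequality $\|Dw\|_{L^1}\le C(\ell^{-1}\|w\|_{L^1}+\ell\,|D^2w|(\Omega))$ with
$\ell=\eps^{1/3}$. It gives $c\le\eps^{-1/3}E^{1/2}+\eps^{-2/3}E$.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{thmenergy}(ii)}
Let $\Delta_j^hf=f(\cdot+he_j)-f$ and $\Omega_r=\{x\in\Omega:\dist(x,\partial\Omega)>r\}$.
For $0<h<r$ we define
\begin{equation*}
 V_1(h,r)=\frac1h\int_{\Omega_r}\psi(|\Delta_2^hP|)\,dx,\qquad
 V_2(h,r)=\frac1h\int_{\Omega_r}\psi(|\Delta_1^hQ|)\,dx\,,
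\end{equation*}
and $V=\max\{V_1,V_2\}$. The translation estimate in $BV$ gives
\begin{equation}\label{eqtransl}
 \|\Delta_j^hDu\|_{L^1(\Omega_r)}\le Nh,\qquad
 \|\Delta_j^h(P,Q)\|_{L^1(\Omega_r)}\le Nh+2\delta\,.
\end{equation}
On $[0,4]$ the function $\psi$ is increasing and comparable to the identity, and
\begin{equation}\label{eqconcave}
 \psi(s)+\psi(s')=\psi(s+s')+2\beta ss'.
\end{equation}
In particular $\psi(|p-p'|)$ obeys the triangle inequality on the unit circle, and
$V_j(h,r)\le V_j(h/n,r-h)$ for integers $n\ge1$. The key estimate improves this by a
fixed factor.

\begin{lemma}[Growth]\label{lemgrowth}
There is $c_1\in(0,1)$ such that, if $n\ge2$ is an integer, $3h<r$ and
$h/n^2\ge\delta$, then
\begin{equation*}
 V(h,r)\le(1-c_1)\,V(h/n^2,r-2h)+CN/n\,.
\end{equation*}
\end{lemma}
\begin{proof}
Exchanging $x_1$ and $x_2$ and conjugating $u$ preserves $K$ and exchanges $V_1$ and
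$V_2$. It thus suffices to estimate $V_1(h,r)$. Let $k=h/n$, $l=h/n^2$ and
$V'=V(l,r-2h)$. Sums run over $j=0,\dots,n^2-1$.

We compute $k^{-1}\Delta_1^k\Delta_2^hu$ in two ways. For almost every $x\in\Omega_r$,
\begin{equation*}
 \frac1k\int_0^k\Delta_2^h\partial_1u(x+te_1)\,dt
 =\frac1n\sum_j\frac1l\int_0^l\Delta_1^k\partial_2u(x+(jl+t)e_2)\,dt\,.
\end{equation*}
We replace the averages by the values at $t=0$, and $Du$ by $(P,Q)$. By
(\ref{eqtransl}),
\begin{equation}\label{eqcompat}
 \Delta_2^hP(x)=\frac1n\sum_j\Delta_1^kQ(x+jle_2)+R(x)\,,
\end{equation}
where $\|R\|_{L^1(\Omega_r)}\le C(Nk+\delta)+Cn(Nl+\delta)\le CNk$.

The excess along a vertical segment,
\begin{equation*}
 \mathfrak e(x)=\sum_j\psi(|\Delta_2^lP(x+jle_2)|)-\psi(|\Delta_2^hP(x)|)\,,
\end{equation*}
is nonnegative and satisfies
\begin{equation}\label{eqexcess}
 \int_{\Omega_{r-h}}\mathfrak e\,dx\le h\bigl(V'-V_1(h,r)\bigr)\,.
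\end{equation}
If $\mathfrak e(x)<2\beta\tau^2$, then (\ref{eqconcave}) shows that each $P(x+jle_2)$
is within distance $\tau$ of $P(x)$ or of $P(x+he_2)$. We call $x\in\Omega_r$ good if
\begin{equation*}
 \mathfrak e(x),\ \mathfrak e(x+ke_1)<2\beta\tau^2\qquad\text{and}\qquad
 |\Delta_1^kP(x)|,\ |\Delta_1^kP(x+he_2)|<\tau\,.
\end{equation*}
By (\ref{eqtransl}) and (\ref{eqexcess}), the other points have measure at most
$Ch(V'-V_1(h,r))+CNk$.

Let $x$ be good, and assume that $p^-=P(x)$ and $p^+=P(x+he_2)$ differ. For each $j$,
Lemma \ref{lemgeom} applies to the values of $(P,Q)$ at $x+jle_2$ and
$x+ke_1+jle_2$. Taking the scalar product of (\ref{eqcompat}) with $(1-\beta s)a$
gives
\begin{equation*}
 \psi(|\Delta_2^hP(x)|)\le\frac{1-\beta\tau}n\sum_j\psi(|\Delta_1^kQ(x+jle_2)|)+|R(x)|\,.
\end{equation*}
This also holds if $p^+=p^-$. We integrate over the good points, use $\psi\le2$ on
the others, and divide by $h$. Since $V_2(k,r-h)\le V'$, we obtain
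\begin{equation*}
 V_1(h,r)\le(1-\beta\tau)V'+C_0\bigl(V'-V_1(h,r)\bigr)+CN/n\,.
\end{equation*}
The assertion follows with $c_1=\beta\tau/(1+C_0)$.
\end{proof}

The boundary data enter only through the next estimate.
\begin{lemma}[Coarse scale]\label{lemstart}
Let $F\in U$. There are $r_0,c_2>0$ such that $V(h,r_0)\ge c_2/N$ whenever
$\delta\le c_2$ and $0<h\le c_2/N$.
\end{lemma}
\begin{proof}
Write $d=\sin\omega_0$, and set $\Phi(p)=(d-p\wedge q_*)\,ip$ and
$\Psi(q)=-(d-p_*\wedge q)\,iq$. For $(p,q)\in K$,
\begin{equation*}
 \Phi(p)\cdot(q-q_*)+\Psi(q)\cdot(p-p_*)=(d-p\wedge q_*)^2+(d-p_*\wedge q)^2.
\end{equation*}
If this vanished, then $p=p_*+sq_*$ and $q=q_*+tp_*$ for some real $s,t$, and
$p\wedge q=d$ would give $st=0$. This is impossible, because $|p_*|,|q_*|<1$. Hence the
expression is at least some $c_0>0$ on $K$.

Let $r_0$ be small, and let $\chi$ be a cutoff function supported in $\Omega_{2r_0}$,
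equal to $1$ on $\Omega_{3r_0}$, with $|D\chi|\le C/r_0$. For $h\le r_0/2$,
(\ref{eqtransl}) yields
\begin{equation*}
 \frac{c_0}2|\Omega|\le\frac1h\int\chi\bigl(\Phi(P)\cdot\Delta_2^hv
 +\Psi(Q)\cdot\Delta_1^hv\bigr)dx+C(Nh+\delta)\,.
\end{equation*}
We move the differences from $v$ to $\chi\Phi(P)$ and $\chi\Psi(Q)$. The terms in which
they act on $\chi$ are bounded, by Hardy's inequality and $\|Dv\|_{L^2}\le C$, by
\begin{equation*}
 \frac C{r_0}\int_{\Omega\setminus\Omega_{4r_0}}|v|\,dx\le
 Cr_0^{1/2}\Bigl\|\frac v{\dist(\cdot,\partial\Omega)}\Bigr\|_{L^2}\le Cr_0^{1/2}\,,
\end{equation*}
with $C$ independent of $r_0$. We fix $r_0$ so that this is at most $c_0|\Omega|/4$.
The other terms are bounded by $C\|v\|_{L^\infty(\Omega_{r_0})}V(h,r_0)$, since $\Phi$
and $\Psi$ are Lipschitz on the circle. Finally, compactly supported functions in the
plane obey $\|f\|_{L^\infty}\le|\partial_1\partial_2f|(\R^2)$. Applied to a cutoff of
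$v$, this gives $\|v\|_{L^\infty(\Omega_{r_0})}\le CN$. Therefore
$c\le NV(h,r_0)+Nh+\delta$, which implies the assertion.
\end{proof}

\begin{lemma}\label{lemLB}
If $F\in U$ and $\eps$ is small, then $\calE(\eps,F)\ge\eps\exp(c\sqrt{|\ln\eps|})$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eqdeltaN}
 \delta\ge\exp(-C\ln^2N)\,.
\end{equation}
We may assume $c_2\le r_0/10$ and $\delta\le c_2$. Let $n=\lceil C_1N^2\rceil$ with
$C_1$ large, $h_j=c_2N^{-1}n^{-2j}$ and $r_{j+1}=r_j-2h_j$, so that $r_j\ge r_0/2$.
If $h_J\ge\delta$, then Lemma \ref{lemstart}, $J$ applications of Lemma
\ref{lemgrowth}, and (\ref{eqtransl}) give
\begin{equation*}
 \frac{c_2}N\le V(h_0,r_0)\le(1-c_1)^JV(h_J,r_J)+\frac{CN}{c_1n}
 \le(1-c_1)^J(N+2)+\frac{c_2}{2N}\,.
\end{equation*}
Thus $J\le C\ln N$. For the first integer $J$ above this bound we have $\delta>h_J$,
which proves (\ref{eqdeltaN}).

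If $E^\eps[u]\ge\eps^{1/2}$, the assertion holds for small $\eps$. Otherwise
$\delta\le C\eps^{1/4}$, and (\ref{eqdeltaN}) gives $\ln^2N\ge c|\ln\eps|$. Since
$E^\eps[u]\ge\eps(N-2)$, the proof is complete.
\end{proof}

\end{document}
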